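# LAST PASSAGE PERCOLATION ON A BRANCHING RANDOM WALK: SMALL STEPS, BIG JUMPS AND THE EXPONENT 3/4

Claude

*Autonomous unpublished manuscript*

We study directed last passage percolation in a cube of side $n$ when the weights form a branching random walk with centered steps. For every step distribution, we bound the mean last passage time above and below in terms of a truncation level for a random walk with $\sqrt{\log n}$ steps.

In the plane, the mean has order $n(\log n)^{3/4}$ if and only if the steps have finite variance, and to first order it then depends on the variance alone. We find the corresponding criterion in every dimension, and we obtain the same order for the planar Gaussian free field. This answers a question of Ganguly, Ginsburg and Nam for both models.

## 1. Introduction

The growth of last passage times is well understood for independent weights. Martin [12] gave a sufficient condition for linear growth. Baslingker, Spivak and Virág [1, 2] recently found the exact condition, together with the order of the mean at finite size. Much less is known for weights that are correlated on all scales, such as a branching random walk or the planar Gaussian free field.

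*Hierarchical weights.* Let $d\ge2$, $n=2^m$ and $V_n=\{0,\dots,n-1\}^d$. For $0\le k\le m$, let $\mathcal B_k$ be the partition of $V_n$ into dyadic cubes of side $2^k$. Attach to every such cube $B$ an independent copy $\xi_B$ of a centered, nondegenerate variable $\xi$. The weight of a site is the sum of $\xi_B$ over the $m+1$ cubes containing it.

Let $\Pi_n$ be the set of directed nearest-neighbor paths from $0$ to $(n-1,\dots,n-1)$, and write $\pi(B)=|\pi\cap B|$. The last passage time is
$$L_n=\max_{\pi\in\Pi_n}\sum_B\xi_B\,\pi(B).$$

Ganguly, Ginsburg and Nam [8] introduced this model with Gaussian steps. In the plane they proved that
$$c\,\frac{n(\log n)^{1/2}}{\log\log n}\le \mathsf E L_n\le C\,n\log n,$$
and that the variance has order $n^2$. They asked for the sharp logarithmic factor, both here and for the free field. We know of no later improvement of these bounds.

*Contributions.* We prove that:

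- the sharp factor is $(\log n)^{3/4}$, for the Gaussian branching random walk in every dimension and for the planar free field;
- an explicit moment condition on $\xi$ is necessary and sufficient for this order, and other exponents occur when it fails;
- in the plane, the leading term depends on a finite-variance step distribution only through its variance.

We do not prove that $\mathsf EL_n/(n(\log n)^{3/4})$ converges, and we do not treat general log-correlated fields.

The exponent has a simple heuristic. Suppose a path is moved sideways by one cube of side $s$ along a stretch of $N$ such cubes. It then exchanges one random walk $S_N$ with $N$ steps for another. Taking the better of the two gains about $\mathsf E|S_N|/N$ per unit length, and changes the slope by about $1/N$. Slope changes on the $m$ scales add in square, so the best choice is $N\approx\sqrt m$. The total gain is about $n\sqrt m\,\mathsf E|S_{\sqrt m}|$, which is $nm^{3/4}$ under finite variance.

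*Sources of the method.* For general step distributions, we separate small steps from big jumps, as in the treatment of large deviations by Denisov, Dieker and Shneer [6]. They cut the steps of a walk at its natural scale. The small steps obey an exponential bound, with tilt equal to the reciprocal of the cutting level, while the big jumps are rare enough to be counted. We make this division on every dyadic scale, and for all paths at once.

Several other ideas are borrowed.

- The exponent $3/4$ is familiar from the matching theorem of Leighton and Shor [11]; see also Talagrand [15], Ding and Wirth [7], and Otto, Palmieri and Wagner [14]. Our upper bound for the free field is essentially an estimate of that type.
- We encode paths using a variant of the square function of Jones [9], and we truncate along a chain as Ossiander [13] does.
- The lower bounds refine a curve from coarse to fine scales, as in [8] and [11].
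- Universality is proved by Lindeberg's method for a smoothed maximum; compare Chatterjee [4].

The branching random walk has an additional difficulty. It is discontinuous across dyadic hyperplanes, so two nearby paths that run almost parallel to an axis can have very different weights. Proposition 2.1 is designed to deal with this.

*Outline.* Section 2 states the results and the main tools, and Section 3 proves the tools. Sections 4 and 5 give the lower and upper bounds. Section 6 treats finite variance, Section 7 the free field, and Section 8 two families of heavy tails.

## 2. Main results and the plan of the proof

Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $d$ and may change from line to line. We write $k(B)$ for the level of a cube and $s(B)=2^{k(B)}$ for its side. Every path has $T=d(n-1)+1$ sites, and
$$\pi(B)\le d\,s(B),\qquad \sum_{B\in\mathcal B_k}\pi(B)=T\le dn. \tag{1}$$

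### 2.1. The truncation level; main results

For $r\ge1$, put
$$\psi_r(x)=\begin{cases}\min(x^2,|x|),&x\le1,\\ x\min(x,r)^{d-1},&x>1.\end{cases}$$
For $N\ge 1$, let $h(N,r)$ be the unique $h>0$ such that
$$N\,\mathsf E\psi_r(\xi/h)=1.$$
This level is nondecreasing in $N$ and in $r$. We will also use that $\psi_r(x/\lambda)\le\psi_r(x)/\lambda$ for $\lambda\ge1$.

The level $h(N,1)$ is the function of Klass [10]. It is comparable to $\mathsf E|S_N|$, so it is a natural scale for the walk. Larger values of $r$ give extra weight to big positive jumps, which a path can seek out.

**Theorem 2.1.** *There are $c$, $C$ and $m_0$, depending only on $d$, such that for every step distribution and all $m\ge m_0$,*
$$c\,n\sqrt m\;h(\sqrt m,\sqrt n)\le\mathsf EL_n\le C\,n\sqrt m\;h(\sqrt m,n).$$

Write $U(x)=\mathsf E\{\xi^d;\,0<\xi\le x\}$.

**Corollary 2.1.** *The ratio $\mathsf EL_n/(nm^{3/4})$ always has a positive lower limit. It is bounded if and only if*
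$$\mathsf E\xi^2<\infty\quad\text{and}\quad U(x)=O\big((\log x)^{(d-2)/4}\big). \tag{2}$$
*In that case $\mathsf E|L_n-\mathsf EL_n|=O(n\sqrt m)$.*

For $d=2$, condition (2) says just that the variance is finite. Let $G_n$ denote $\mathsf EL_n$ for standard Gaussian steps.

**Theorem 2.2.** *Suppose that $\mathsf E\xi^2=\sigma^2<\infty$. If $d\ge3$, suppose also that $U(x)=o((\log x)^{(d-2)/4})$. Then $L_n/G_n\to\sigma$ in $L^1$.*

**Theorem 2.3.** *Let $d=2$, and let $X$ be the discrete Gaussian free field on $V_n$, equal to zero outside $V_n$. Then $\max_{\pi\in\Pi_n}\sum_{v\in\pi}X_v$ has mean of order $n(\log n)^{3/4}$ and variance $O(n^2)$.*

### 2.2. Plan of the proof

The lower bound makes the heuristic rigorous. We use the Marcinkiewicz–Zygmund inequality [5]: for independent centered variables $Y_i$, the quantities $\mathsf E|\sum Y_i|$ and $\mathsf E(\sum Y_i^2)^{1/2}$ agree up to universal factors. For independent copies $\xi_i$ of $\xi$, set
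$$\beta_N=\mathsf E(\xi_1^2+\dots+\xi_N^2)^{1/2}.$$
This sequence is nondecreasing and subadditive.

**Lemma 2.1.** *We have $\beta_N\ge h(N,1)/6$.*

For the upper bound, we describe each path at every resolution $2^j$. We use partitions $\mathcal A_0,\dots,\mathcal A_{m+1}$ of $\Pi_n$, where $\mathcal A_0$ consists of singletons, $\mathcal A_{m+1}=\{\Pi_n\}$, and $\mathcal A_j$ refines $\mathcal A_{j+1}$. Let $A_j(\pi)$ be the class of $\pi$ in $\mathcal A_j$.

For $A\in\mathcal A_j$ and a cube $B$ with $k(B)\ge j-1$, define
$$a_A(B)=\begin{cases}\min_{\pi\in A}\pi(B),&k(B)\ge j,\\0,&k(B)=j-1,\end{cases}\qquad \delta_A(B)=\max_{\pi\in A}\pi(B)-a_A(B).$$
Along the classes $A=A_j(\pi)$, the intervals $[a_A(B),\,a_A(B)+\delta_A(B)]$ are nested and shrink to $\{\pi(B)\}$ as $j$ decreases to $0$.

**Proposition 2.1.** *There are such partitions, and numbers $\ell(A)\ge0$ attached to the classes of each, with the following properties.*

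(i) *For each $j$, $\sum_{A\in\mathcal A_j}e^{-\ell(A)}\le1$.*

(ii) *For each $\pi$, $\sum_{j=0}^m2^j\ell(A_j(\pi))\le Cn\sqrt m$.*

(iii) *If $\pi,\pi'\in A\in\mathcal A_j$, then $|\pi(t)-\pi'(t)|_\infty\le3\cdot2^j$ for all $t$, where $\pi(t)$ is the site reached after $t$ steps.*

(iv) *If $A\in\mathcal A_j$ and $k\ge j-1$, then $\sum_{B\in\mathcal B_k}\delta_A(B)^2\le Cn\,4^j2^{-k}$.*

Describing each resolution separately, with a description length $n2^{-j}$ for every path, would give $nm$ in (ii). The saving of $\sqrt m$ expresses that no path can bend substantially on every scale. The next lemma turns exponential bounds into estimates that hold for all classes simultaneously.

**Lemma 2.2.** *Suppose that $\mathsf Ee^{X_A}\le e^\omega$ for all $A\in\mathcal A_j$. Then there is a random variable $R\ge0$ with $\mathsf ER\le1$ such that $X_A\le\ell(A)+\omega+R$ for all $A\in\mathcal A_j$.*

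## 3. Proofs for Section 2.2

*Proof of Lemma 2.1.* If $Y_1,\dots,Y_N$ are i.i.d. and nonnegative with $N\mathsf P\{Y_1>0\}\le1$, then
$$\mathsf E\max_iY_i\ge N\,\mathsf EY_1\,(1-1/N)^{N-1}\ge N\,\mathsf EY_1/e. \tag{3}$$
Rescale so that $h(N,1)=1$. If $N\mathsf E\{|\xi|;|\xi|>1\}\ge1/2$, apply (3) to $Y_i=|\xi_i|1\{|\xi_i|>1\}$.

Otherwise $Q=\sum_i\xi_i^21\{|\xi_i|\le1\}$ satisfies $1/2\le\mathsf EQ\le1$ and $\mathsf EQ^2\le2$. Hölder's inequality then gives $\mathsf E\sqrt Q\ge(\mathsf EQ)^{3/2}(\mathsf EQ^2)^{-1/2}\ge1/4$. □

*Proof of Lemma 2.2.* Take $R=\log(1+\sum_Ae^{X_A-\ell(A)-\omega})$, and use (i) and Jensen's inequality. □

To prove Proposition 2.1, we represent a path by its crossing times
$$\tau_i(y)=\#\{t:\pi_i(t)<y\},\qquad 1\le i\le d,\quad y=0,\dots,n.$$
Each $\tau_i$ increases strictly from $0$ to $T$. For a rectangle $D=\prod_i[p_i,q_i)$ with integer corners,
$$\pi(D)=\big(\min_i\tau_i(q_i)-\max_i\tau_i(p_i)\big)^+. \tag{4}$$

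Fix one function $\tau=\tau_i$ and interpolate it linearly between the integers. For a dyadic interval $I\subset[0,n]$ with $|I|\ge1$, let $\tau(I)$ be the increment of $\tau$ over $I$. Let $D_I$ be the largest distance on $I$ between $\tau$ and its chord. Put
$$M_I=\frac{\tau(I)}{|I|}\ge1,\qquad \Lambda_I=\sqrt{|I|\,\tau(I)},\qquad \kappa_I=\frac{D_I}{\tau(I)}\le1.$$
Note that $D_I=\kappa_I\Lambda_I\sqrt{M_I}$.

**Lemma 3.1.** *We have $\sum_I\kappa_I^2\Lambda_I\le Cn$.*

*Proof.* Let $J$ be a dyadic interval with $|J|\ge2$ and halves $J',J''$. Set $E_J=\Lambda_J-\Lambda_{J'}-\Lambda_{J''}$, and let $c_J$ be the distance between $\tau$ and its chord at the midpoint of $J$. For $|J|\le1$, set $E_J=c_J=0$.

Write $\tau(J')=(1+x)\tau(J)/2$. Then $c_J=|x|\tau(J)/2$, and
$$E_J=\Lambda_J\Big(1-\frac{\sqrt{1+x}+\sqrt{1-x}}2\Big)\ge\frac{\Lambda_Jx^2}8.$$
From this and by telescoping,
$$c_J^2\le2E_J\,\tau(J)^{3/2}|J|^{-1/2},\qquad \sum_JE_J\le\sqrt{nT}. \tag{5}$$

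Fix $I$ with $\kappa_I>0$, and choose $l$ with $2^{-l}\le\kappa_I/2<2^{1-l}$. Let $\mathcal D_j$ be the family of the $2^j$ dyadic subintervals of $I$ of length $2^{-j}|I|$. Since $\tau$ is monotone, $D_I$ exceeds the largest deviation from the chord at the endpoints of $\mathcal D_l$ by at most $2^{-l}\tau(I)\le D_I/2$. Therefore
$$D_I/2\le\sum_{j<l}\max_{J\in\mathcal D_j}c_J.$$

For $j<l$ and $J\in\mathcal D_j$, we have $\tau(J)\le2^{-j}\tau(I)+2D_I\le5\cdot2^{-j}\tau(I)$. By (5), $c_J^2\le C2^{-j}E_J\,\tau(I)^2/\Lambda_I$. The Cauchy–Schwarz inequality now yields
$$\kappa_I^2\Lambda_I\le C\sum_{j\ge0}2^{-j/2}\sum_{J\in\mathcal D_j}E_J.$$
Sum over $I$. Each $J$ occurs at most once for each $j$, so (5) completes the proof. □

*Proof of Proposition 2.1.* *The partitions.* Let $u=2^j$ with $1\le j\le m$. Starting from $[0,n]$, halve an interval $I$ if $\kappa_I\Lambda_I>u$, and repeat with its halves. This produces a finite binary tree whose leaves satisfy $D_I\le u\sqrt{M_I}$.

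Label each halved interval $I=[a,b]$ by the integer
$$z_I=2\lfloor\tau((a+b)/2)/u\rfloor-\lfloor\tau(a)/u\rfloor-\lfloor\tau(b)/u\rfloor,$$
so that $|z_I|\le2D_I/u+2$. Call the labeled tree the *$u$-code* of $\tau$. It determines $\lfloor\tau/u\rfloor$ at the endpoints of all leaves.

Let $p(z)$ be the probability on $\mathbb Z$ proportional to $(1+|z|)^{-2}$. Define the *length* of a code as $-\log(2^{-\#\text{nodes}}\prod_Ip(z_I))$. The numbers $e^{-\text{length}}$ are probabilities of outcomes of a labeled Galton–Watson tree, so their sum is at most one.

Two paths lie in the same class $A\in\mathcal A_j$ if they have the same $2^{j'}$-codes for all $j\le j'\le m$ and all $d$ coordinates. Let $\ell(A)$ be the sum of the lengths of these codes. Put $\ell=T\log d$ on $\mathcal A_0$ and $\ell=0$ on $\mathcal A_{m+1}$. Then (i) holds.

*Property* (ii). The $u$-code has length at most $C+C\sum_I\log(2+D_I/u)$, where the sum is over intervals with $\kappa_I\Lambda_I>u$. Multiplying by $u$ and summing over dyadic $u$ gives at most
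$$Cn+C\sum_I\kappa_I\Lambda_I\log(2+M_I).$$
Since $\Lambda_I=|I|\sqrt{M_I}$ and $M_I\ge1$,
$$\sum_I\Lambda_I\log^2(2+M_I)\le C\sum_I\tau(I)=C(m+1)T.$$
By Lemma 3.1 and Cauchy–Schwarz, the preceding expression is at most $Cn\sqrt m$. Including the coarser codes in $\ell(A)$ costs a factor $2$, so (ii) follows.

*Property* (iii). Only $1\le j\le m$ needs proof. Let $\tau$ and $\tau'$ have the same $u$-code, and let $\bar\tau$ and $\bar\tau'$ be their linear interpolations over the leaves. These have slopes at least $1$ and differ by less than $u$.

On a leaf, $|\tau-\bar\tau|\le uM_I$. Together with monotonicity, this gives $\bar\tau(y-u)\le\tau(y)\le\bar\tau(y+u)$ whenever the arguments lie in $[0,n]$. The same holds for $\tau'$. Hence, for $y+3u\le n$,
$$\tau(y)\le\bar\tau(y+u)\le\bar\tau'(y+2u)\le\tau'(y+3u).$$
This and the symmetric inequality imply (iii).

*Property* (iv). The case $j=0$ is trivial. For $k=j-1$, property (iii) shows that the paths of $A$ meet at most $Cn2^{-k}$ cubes of $\mathcal B_k$, and (1) applies.

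Now let $k\ge j\ge1$ and fix $\pi^0\in A$. Let $\varepsilon_i(y)$ be the difference between the largest and smallest values of $\tau_i(y)$ on $A$. Consider $y\in2^k\mathbb Z\cap[0,n]$ and the $u$-code of the $i$th coordinate of $\pi^0$, where $u=2^j$.

If $y$ is an endpoint of a leaf, then $\varepsilon_i(y)<u$. If $y$ is interior to a leaf $I$, then $|I|\ge2u$. In that case every path in $A$ has mean slope at most $M_I+1\le2M_I$ on $I$, and so $\varepsilon_i(y)\le8u\sqrt{M_I}$. A leaf has at most $|I|2^{-k}$ such interior points. Therefore
$$\sum_{y\in2^k\mathbb Z\cap[0,n]}\varepsilon_i(y)^2\le Cu^2\,n2^{-k}. \tag{6}$$

For $B\in\mathcal B_k$, the number $\delta_A(B)$ is at most the number of times $t$ at which some, but not all, paths of $A$ are in $B$. At such a time, $\pi^0(t)$ is within distance $3\cdot2^k$ of $B$. Moreover, $t$ lies in the window $[\min_A\tau_i(y),\max_A\tau_i(y))$ for one of the $2d$ faces $(i,y)$ of $B$.

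Let $e(B,i,y)$ count the times in this window at which $\pi^0(t)$ is that close to $B$. Then
$$\delta_A(B)^2\le2d\sum_{\text{faces of }B}e(B,i,y)^2,\qquad \sum_{B\in\mathcal B_k}e(B,i,y)\le7^d\varepsilon_i(y).$$
Thus $\sum_B\delta_A(B)^2\le C\sum_{i,y}\varepsilon_i(y)^2$, and (6) gives (iv). □

## 4. Proof of Theorem 2.1: the lower bound

### 4.1. Bending a curve

Call a piecewise linear curve $\gamma:[0,n]\to[0,n]^d$ *admissible* if it joins $0$ to $(n,\dots,n)$, satisfies $\gamma_1(t)=t$, and has all slopes in $[1/2,3/2]$.

Such a curve defines a path $\pi^\gamma\in\Pi_n$: increase coordinate $i$ whenever $\gamma_i$ reaches one of $1,\dots,n-1$, breaking ties in the order of $i$. This path contains $\lfloor\gamma(t)\rfloor$ for all $t<n$. For integers $a<b$, its sites with first coordinate in $[a,b)$ depend only on $\gamma|_{[a,b]}$.

The crossing times of $\pi^\gamma$ are $\tau_i(y)=|\gamma(\gamma_i^{-1}(y))|_1+O(1)$. By (4) and the bounds on the slopes, we obtain an insensitivity property. For admissible $\gamma,\tilde\gamma$, every rectangle $D$ and every $\varepsilon\ge1$,
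$$\|\gamma-\tilde\gamma\|_\infty\le\varepsilon\quad\Longrightarrow\quad|\pi^\gamma(D)-\pi^{\tilde\gamma}(D)|\le C\varepsilon. \tag{7}$$

Let $N$ be the smallest power of two with $N\ge128\sqrt{dm}$. We start from the diagonal and modify it in at most $m$ *stages*. The stages are indexed by decreasing powers of two $s\le n/N$, with consecutive ratios at least $4$.

The *cells* of stage $s$ are the dyadic intervals $I\subset[0,n]$ of length $Ns$. Let $\varphi_I$ vanish outside $I$, equal $1$ on the middle half of $I$, and be linear on the two outer quarters. The current curve is linear on $I$. Call $I$ *free* if all its slopes there lie in $[3/4,5/4]$. On a free cell we may add $w_I\varphi_I$ to the curve, where
$$w_I\in\{0\}\times[-4s,4s]^{d-1}.$$
Other cells are left unchanged at this stage.

**Lemma 4.1.** *Whatever vectors $w_I$ are chosen, the curve remains admissible, and at every stage at least $3/4$ of the cells are free.*

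*Proof.* One stage changes each slope by at most $16/N\le1/4$, which proves admissibility. The added derivative has mean zero on each cell, where the previous derivative is constant. By orthogonality,
$$\int_0^n|\gamma'(t)-(1,\dots,1)|_2^2\,dt\le ndm(16/N)^2\le n/64$$
at every stage. The integrand exceeds $1/16$ on cells that are not free. □

### 4.2. Small steps

We allow a weight profile inside each cube, since Section 7 needs one. Let $g_B$ be an average of indicators of (possibly empty) rectangles contained in $B$. Write $\pi(g_B)=\sum_{v\in\pi}g_B(v)$. A *column* is the family of all cubes of one side $s$ that share their range of first coordinates. Assume the following.

**(P)** For some $c_0>0$, every admissible $\gamma$ and every column of side $s\ge64$, some cube $B$ of the column has $\pi^\gamma(g_B)\ge c_0s$.

The profile $g_B=1_B$ satisfies (P), because $\pi^\gamma$ has at least $s$ sites in a column and they lie in at most $3^{d-1}$ cubes.

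**Proposition 4.1.** *Under* (P), *there are $c$ and $m_0$, depending only on $d$ and $c_0$, such that for $m\ge m_0$,*
$$\mathsf E\max_\pi\sum_B\xi_B\,\pi(g_B)\ge c\,n\sqrt m\;h(\sqrt m,1).$$

*Proof.* Let $K\ge64$ be a power of two, chosen below. Use the stages $s=K^i\le n/N$, $i\ge1$.

On a free cell $I$ of stage $s$, consider the two options $w_I=0$ and $w_I=4s\,e_2$. Let $W^0$ and $W^1$ be the weights that the corresponding paths collect from the cubes of side $s$ in the $N$ columns over $I$. Choose the option with the larger weight.

Condition on the cubes of side greater than $s$; they determine the current curve. In each of the $N/2$ middle columns, the two paths meet no common cube. By (P), $W^0-W^1$ is therefore a linear combination of independent steps in which at least $N/2$ coefficients are $c_0s$ or more. Both weights are centered, so
$$\mathsf E\max(W^0,W^1)=\tfrac12\mathsf E|W^0-W^1|\ge c_1s\,\beta_N,$$
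where $c_1>0$ depends only on $c_0$.

We must check that the later stages preserve this gain. For each option $i$, run the later stages inside $I$. Let $\tilde W^i$ be the weight that the resulting path collects from the cubes of side $s$ over $I$. The resulting curve depends only on the option and on smaller cubes, and it lies within $8s/K$ of the curve for that option.

Condition on the smaller cubes as well. By (7), $\tilde W^i-W^i$ is then a linear combination of at most $CN$ steps, with fixed coefficients bounded by $Cs/K$. Hence
$$\mathsf E|\tilde W^i-W^i|\le Cs\,\beta_N/K.$$
The weight finally collected is at least $\max(W^0,W^1)-\sum_i|\tilde W^i-W^i|$. Choose $K$ so large that its conditional mean is at least $c_1s\beta_N/2$.

Over a cell that is not free, the final curve is conditionally independent of the cubes of side $s$, so these contribute mean zero. The same is true of all levels that are not stages. For large $m$ there are at least $cm$ stages, each with at least $3n/(4Ns)$ free cells. The total mean is thus at least $cnm\beta_N/N$, and Lemma 2.1 finishes the proof. □

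### 4.3. Big jumps

Put $b=h(\sqrt m,1)$ and $h=h(\sqrt m,\sqrt n)$. Proposition 4.1 gives
$$\mathsf EL_n\ge cn\sqrt m\,b, \tag{8}$$
so we may assume that $h\ge3b$. Define
$$L_n^+=\max_\pi\sum_B\pi(B)\,\xi_B1\{\xi_B>h\}. \tag{9}$$

Choose a maximizer in (9) as a function of the variables $\xi_B1\{\xi_B>h\}$. Given these variables, a step that does not exceed $h$ has mean
$$\mathsf E\{\xi\mid\xi\le h\}\ge-2\,\mathsf E\{\xi;\xi>h\}\ge-2b/\sqrt m.$$
Here we used $\mathsf P\{\xi>h\}\le m^{-1/2}\le1/2$. It follows that $\mathsf EL_n\ge\mathsf EL_n^+-Cn\sqrt m\,b$. Combined with (8), this gives $\mathsf EL_n\ge c\,\mathsf EL_n^+$. It remains to prove that $\mathsf EL_n^+\ge cn\sqrt m\,h$.

Since $\sqrt m\,\mathsf E\psi_1(\xi/h)\le b/h\le1/3$, the definition of $h$ implies at least one of
$$\sqrt m\,\mathsf E\{(\xi/h)^d;\,h<\xi\le n^{2/3}h\}\ge1/3, \tag{10}$$
$$\sqrt m\,n^{(d-1)/2}\,\mathsf E\{\xi/h;\,\xi>n^{2/3}h\}\ge1/3. \tag{11}$$

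*Suppose that* (11) *holds.* The definition of $h$ also gives $\mathsf P\{\xi>n^{2/3}h\}\le n^{-d/2-1/6}$. Let $l$ be the largest power of two with $l^d\le n^{d/2+1/6}$. A path can visit one prescribed site in each of the $n/l$ diagonal cubes of side $l$. Using only level $0$, we find from (3) that
$$\mathsf EL_n^+\ge c\,n\,l^{d-1}\,\mathsf E\{\xi;\xi>n^{2/3}h\}\ge c\,nh\,n^{(d-1)/(6d)}m^{-1/2}\ge c\,nh\sqrt m.$$

*Suppose that* (10) *holds.* Use the stages $s=4^i\in[n^{2/3},n/N]$; for large $m$ there are at least $cm$ of them. Call a cube *$s$-heavy* if $s(B)\le s$ and $s(B)\xi_B>sh$. Its *center* is that of the corresponding real cube in $[0,n]^d$.

In each cell we select at most one heavy cube and make the curve pass through its center. A cell is *blocked* if its interior contains the first coordinate of a center selected at an earlier stage. At most $1/3$ of the cells are blocked. Hence at least $5/12$ of the cells are free and unblocked, and we modify only these.

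In such a cell $I$, look for an $s$-heavy cube whose center $z$ has $z_1$ in the middle half of $I$ and $|z-\gamma(z_1)|_\infty\le4s$. If there is one, select it by a fixed rule and take $w_I=z-\gamma(z_1)$. Otherwise take $w_I=0$.

Before stage $s$, only the indicators of the events $\{s(B)\xi_B>s'h\}$ with $s'\ge4s$ have been used. Given these, the cubes are independent. A cube of side $2^k\le s$ is then $s$-heavy with probability at least $\mathsf P\{sh<2^k\xi\le4sh\}$. The search region contains at least $(N/2)(s2^{-k})^d$ centers of level $k$. The conditional mean number of heavy cubes found is therefore at least
$$\frac N2\sum_{2^k\le s}(s2^{-k})^d\,\mathsf P\{sh<2^k\xi\le4sh\}\ge cN\,\mathsf E\{(\xi/h)^d;h<\xi\le sh\}\ge c.$$
By independence, a cube is selected with conditional probability at least $c$.

Blocking ensures that the selected cubes are distinct and that the final curve passes through all their centers. Its slopes are at most $3/2$, so $\pi^\gamma(B)\ge2s(B)/3$ for each selected cube. A cube selected at stage $s$ thus contributes at least $2sh/3$ to (9). Summing over cells and stages gives $\mathsf EL_n^+\ge cnmh/N\ge cn\sqrt m\,h$. □

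## 5. Proof of Theorem 2.1: the upper bound

### 5.1. Small steps

The next estimate contains an integer parameter $r\ge0$. We need $r=0$ here and large $r$ in Section 6. Put
$$J(B)=(k(B)+1-r)^+,\qquad a^{(r)}(\pi,B)=a_{A_{J(B)}(\pi)}(B).$$
In particular, $a^{(0)}=0$.

**Proposition 5.1.** *Let $H>0$, and let the variables $\zeta_B$ be i.i.d. and centered, with variance $v$ and $|\zeta_B|\le2^{-r}H/d$. Then*
$$\mathsf E\max_\pi\sum_B\zeta_B\big(\pi(B)-a^{(r)}(\pi,B)\big)\le Cn\Big(H\sqrt m+\frac{2^{-r}mv}H\Big).$$

*Proof.* Fix $\pi$ and a cube $B$ with $J=J(B)\ge1$; the other cubes contribute zero. Abbreviate $a_j=a_{A_j(\pi)}(B)$ and $\delta_j=\delta_{A_j(\pi)}(B)$.

Let $\nu$ be the largest $j\le J$ with $\delta_j|\zeta_B|>2^jH$, and put $\nu=0$ if there is none. By (1) and the bound on $\zeta_B$, we have $\nu<J$. For $0\le j<J$, define
$$Z_j(B)=1\{\nu\le j\}(a_j-a_{j+1})\zeta_B+1\{\nu=j\}\,\delta_j|\zeta_B|.$$
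This depends only on $\zeta_B$ and $A_j(\pi)$. Since the intervals $[a_j,a_j+\delta_j]$ are nested,
$$|Z_j(B)|\le2\delta_{j+1}|\zeta_B|\,1\{\nu\le j\}\le2^{j+2}H. \tag{12}$$
The sum over $j$ equals $(a_\nu-a_J)\zeta_B+\delta_\nu|\zeta_B|$. As $\delta_0=0$, we obtain
$$0\le\sum_{j<J}Z_j(B)-(\pi(B)-a_J)\zeta_B\le2\delta_\nu|\zeta_B|\le2\sum_{j<J}\frac{\delta_j^2\zeta_B^2}{2^jH}. \tag{13}$$

For $A=A_j(\pi)$, let $Z_A$ be the sum of $Z_j(B)$ over the cubes with $J(B)>j$, that is, with $k(B)\ge j+r$. By the first inequality in (13), it suffices to bound $\sum_{j=0}^mZ_{A_j(\pi)}$.

Take expectations in (13) and use Proposition 2.1(iv). For every $\pi$, this gives
$$\sum_{j=0}^m\mathsf EZ_{A_j(\pi)}\le Cnm\,2^{-r}v/H. \tag{14}$$

The summands of $Z_A$ are independent. By (12) and (iv), their variances add up to at most $Cn2^{j-r}v$. We tilt by the reciprocal of the truncation level, setting
$$X_A=(Z_A-\mathsf EZ_A)/(2^{j+3}H).$$
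Since $e^x\le1+x+x^2$ for $|x|\le1$, we have $\log\mathsf Ee^{X_A}\le Cn2^{-j-r}v/H^2$. Lemma 2.2 gives, for all $A\in\mathcal A_j$,
$$Z_A-\mathsf EZ_A\le2^{j+3}H\big(\ell(A)+R_j\big)+Cn2^{-r}v/H,$$
where $R_j\ge0$ and $\mathsf ER_j\le1$. Sum over $j$, and apply Proposition 2.1(ii) and (14). □

### 5.2. Big jumps

From now on, $h=h(\sqrt m,n)$, and $L_n^+$ is defined by (9) with this $h$. Put
$$R^*=d\sum_Bs(B)\xi_B\,1\{s(B)\xi_B>nh\}.$$

**Lemma 5.1.** *We have $\mathsf ER^*\le2dnh/\sqrt m$ and $\mathsf EL_n^+\le Cnh\sqrt m$.*

*Proof.* Counting the cubes of each level gives
$$\mathsf ER^*=dn\sum_{i=0}^m2^{i(d-1)}\,\mathsf E\{\xi;\xi>2^ih\}\le2dnh\,\mathsf E\psi_n(\xi/h),$$
which is the first claim.

Every cube with $\xi_B>h$ that is not counted in $R^*$ has a *type* $j\in\{0,\dots,m-1\}$, defined by $2^jh<s(B)\xi_B\le2^{j+1}h$. A cube of type $j$ has $k(B)\le j$.

For $A\in\mathcal A_j$, let $X_A$ be the number of cubes of type $j$ met by some path of $A$. By Proposition 2.1(iii), these paths meet at most $Cn2^{-j}2^{(j-k)d}$ cubes of level $k\le j$. Thus $X_A$ is a sum of independent indicators, and
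$$\mathsf EX_A\le Cn2^{-j}\sum_{i=0}^j2^{id}\,\mathsf P\{2^ih<\xi\le2^{i+1}h\}\le Cn2^{-j}/\sqrt m.$$
Also $\log\mathsf Ee^{X_A}\le2\mathsf EX_A$. By (1) and Lemma 2.2,
$$L_n^+\le R^*+\max_\pi\sum_{j<m}d\,2^{j+1}h\Big(\ell(A_j(\pi))+\frac{Cn2^{-j}}{\sqrt m}+R_j\Big),$$
with $\mathsf ER_j\le1$. Proposition 2.1(ii) gives the second claim. □

*Proof of the upper bound.* Let $\mu=\mathsf E\{\xi;|\xi|\le h\}$ and $\zeta=\xi1\{|\xi|\le h\}-\mu$. Since $\xi$ is centered, the definition of $h$ gives
$$|\mu|\le h/\sqrt m,\qquad \mathsf E\zeta^2\le h^2/\sqrt m,\qquad |\zeta|\le2h.$$
Now $\xi\le\zeta+\mu+\xi1\{\xi>h\}$. Each of the three terms contributes at most $Cnh\sqrt m$ to $\mathsf EL_n$. For the first, use Proposition 5.1 with $r=0$ and $H=2dh$. For the second, use (1). For the third, use Lemma 5.1. □

## 6. Steps with finite variance

In this section, constants may depend on the step distribution.

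### 6.1. The moment criterion

*Proof of Corollary 2.1.* Choose $a$ with $v=\mathsf E\{\xi^2;|\xi|\le a\}>0$. For large $N$ we have $h(N,1)\ge a$, and hence $h(N,1)^2\ge Nv$. Theorem 2.1 gives the positive lower limit.

*Necessity.* Suppose that the ratio is bounded. By Theorem 2.1, there is an $A\ge1$ such that $h=Am^{1/4}$ satisfies $\sqrt m\,\mathsf E\psi_{\sqrt n}(\xi/h)\le1$ for all large $m$. Consequently
$$\mathsf E\{\xi^2;|\xi|\le h\}\le A^2,\qquad U(\sqrt n\,h)\le h^d/\sqrt m=A^dm^{(d-2)/4}.$$
These two bounds give (2).

*Sufficiency.* Split $\{\xi>nh\}$ into dyadic ranges. For every $h>0$, this gives
$$\mathsf E\psi_n(\xi/h)\le\frac{\mathsf E\xi^2}{h^2}+\frac2{h^d}\sum_{i\ge0}2^{-i}\,U(2^{i+1}nh). \tag{15}$$
Under (2), the right side is $O(m^{-1/2})$ for $h=m^{1/4}$. Hence $h(\sqrt m,n)=O(m^{1/4})$, and Theorem 2.1 applies.

*Concentration.* Assume (2) and let $h=h(\sqrt m,n)$. Let $\hat L$ be the last passage time for the steps $\hat\xi_B=\min(\xi_B,nh/s(B))$, and let $\hat\pi$ be a maximizer. Then $0\le L_n-\hat L\le R^*$.

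The Efron–Stein inequality [3] states that $\operatorname{Var}\hat L\le\sum_B\mathsf E(\hat L-\hat L^{(B)})_+^2$, where $\hat L^{(B)}$ is computed after resampling $\xi_B$. Testing $\hat L^{(B)}$ on $\hat\pi$ gives
$$\operatorname{Var}\hat L\le2\,\mathsf E\sum_B\hat\pi(B)^2\big((\hat\xi_B^+)^2+\mathsf E\xi^2\big).$$
By (1), we have $\sum_B\hat\pi(B)^2\le2d^2n^2$ and $\hat\pi(B)\hat\xi_B\le dnh$. Separating the cubes with $\xi_B>h$, we obtain
$$\operatorname{Var}\hat L\le Cn^2(h^2+\mathsf E\xi^2)+2dnh\,\mathsf EL_n^+=O(n^2m).$$
Together with the bound on $\mathsf ER^*$ in Lemma 5.1, this proves the last claim. □

### 6.2. Universality

Write $\mathcal L_n(\xi)=\mathsf EL_n/(nm^{3/4})$.

**Lemma 6.1.** *If $\xi$ and $\xi'$ are centered, bounded by $M$, and have the same variance, then $\mathcal L_n(\xi)-\mathcal L_n(\xi')\to0$.*

*Proof.* Fix $r\ge1$ and $\eta>0$, and put $\tilde W(\pi)=\sum_B\xi_B\,a^{(r)}(\pi,B)$. Apply Proposition 5.1 to $\xi$ and to $-\xi$, with $H=2^{-r/2}m^{1/4}$. For large $m$, this gives
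$$|\mathsf EL_n-\mathsf E\max\tilde W|\le C2^{-r/2}nm^{3/4}, \tag{16}$$
where $C$ depends only on $d$ and $M$.

We smooth the maximum, using the temperature $\theta_j=\eta2^jm^{1/4}$ at resolution $2^j$. Set $F_{\{\pi\}}=\tilde W(\pi)$. For $A'\in\mathcal A_{j+1}$, set
$$F_{A'}=\theta_j\log\sum_{A\in\mathcal A_j,\,A\subset A'}e^{F_A/\theta_j-\ell(A)}.$$
Let $F=F_{\Pi_n}$. By Proposition 2.1(i) and (ii),
$$\max\tilde W-C\eta\,nm^{3/4}\le F\le\max\tilde W. \tag{17}$$

The numbers $\exp\{(F_A-F_{A'})/\theta_j-\ell(A)\}$ are transition probabilities from $A'$ to its subclasses. Fix $B$, put $J=J(B)$, and let $\partial$ denote differentiation in $\xi_B$. For $A\in\mathcal A_j$ with $j\ge J$,
$$\partial F_A=\langle a_{A_J}(B)\rangle\in[0,d\,s(B)],$$
where $\langle\cdot\rangle$ averages over the random chain $A=A_j\supset\dots\supset A_J$.

The logarithmic derivative of the probability of this chain is
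$$\Theta=\sum_{i=J}^{j-1}\frac{\partial F_{A_i}-\partial F_{A_{i+1}}}{\theta_i}.$$
Put $\rho=d2^r/(\eta m^{1/4})$, so that $\sum_{i\ge J}d\,s(B)/\theta_i\le\rho$. Then $|\Theta|\le\rho$, which gives $|\partial^2F_A|\le\rho\,\partial F_A$. This in turn gives $|\partial\Theta|\le2\rho^2$. Therefore
$$|\partial^3F|=|\langle a_{A_J}(B)(\Theta^2+\partial\Theta)\rangle|\le3\rho^2\,\partial F.$$
Moreover, $\partial F$ changes by a factor of at most $e^{2M\rho}$ as $\xi_B$ ranges over $[-M,M]$.

Now let each cube independently have the law of $\xi$ with probability $t$, and that of $\xi'$ otherwise. The derivative of $\mathsf EF$ in $t$ is the sum over $B$ of the effects of exchanging the two laws at $B$. Their first two moments agree, so Taylor's formula gives
$$\Big|\frac d{dt}\mathsf EF\Big|\le M^3\rho^2e^{2M\rho}\,\mathsf E\sum_B\frac{\partial F}{\partial\xi_B}\le M^3\rho^2e^{2M\rho}(m+1)T=O(n\sqrt m).$$
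Combine this with (16) and (17) for both laws. Let $m\to\infty$, and then $r\to\infty$ and $\eta\to0$. □

*Proof of Theorem 2.2.* Let $\xi^M$ equal $\xi$ on $\{|\xi|\le M\}$ and $\mathsf E\{\xi\mid|\xi|>M\}$ on the complement. This variable is bounded and centered, and it is a conditional expectation of $\xi$. Put $\zeta=\xi-\xi^M$. The maximum is convex and subadditive, so
$$\mathcal L_n(\xi^M)\le\mathcal L_n(\xi)\le\mathcal L_n(\xi^M)+\mathcal L_n(\zeta).$$

For every $\varepsilon>0$, we claim that
$$\limsup_{m\to\infty}\sqrt m\;\mathsf E\psi_n\big(\zeta/(\varepsilon m^{1/4})\big)\le\mathsf E\zeta^2/\varepsilon^2.$$
For $d=2$ this follows from $\psi_n(x)\le x^2$. For $d\ge3$ it follows from (15), since $\zeta$ differs from $\xi$ by a bounded amount and so inherits the assumption on $U$. By Theorem 2.1, $\limsup_n\mathcal L_n(\zeta)\le C(\mathsf E\zeta^2)^{1/2}$ with $C=C(d)$. This bound tends to zero as $M\to\infty$.

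Let $\chi$ be a fair random sign. Lemma 6.1 gives $\mathcal L_n(\xi^M)=(\operatorname{Var}\xi^M)^{1/2}\mathcal L_n(\chi)+o(1)$. By Corollary 2.1, $\mathcal L_n(\chi)$ is bounded and has a positive lower limit. Letting $M\to\infty$, we obtain
$$\mathcal L_n(\xi)=\sigma\mathcal L_n(\chi)+o(1).$$
The same holds for Gaussian steps, so $\mathsf EL_n/G_n\to\sigma$. The concentration bound in Corollary 2.1 completes the proof. □

## 7. The Gaussian free field

Let $d=2$. For functions $x$ vanishing outside $V_n$, let $\mathcal E(x)=\sum(x_v-x_{v'})^2$, summed over the edges of $\mathbb Z^2$. The field $X$ has density proportional to $e^{-\mathcal E(x)/2}$, so
$$\operatorname{Var}\langle\mu,X\rangle=\sup\{\langle\mu,x\rangle^2:\mathcal E(x)\le1\}. \tag{18}$$
Write $X(\pi)=\sum_{v\in\pi}X_v$. We use two standard facts about finite centered Gaussian families; see [3, 15].

- The variance of the maximum is at most the largest variance.
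- If all increments of one family have variances at most those of another, then the expected maxima are ordered in the same way (Sudakov–Fernique).

*Proof of Theorem 2.3: upper bound.* Suppose that $|\pi(t)-\pi'(t)|_\infty\le\varepsilon$ for all $t$. These two sites lie on the antidiagonal $v_1+v_2=t$. They can be joined by at most $2\varepsilon$ edges running between that antidiagonal and the next. Different values of $t$ use different edges. By (18) and Cauchy–Schwarz,
$$\operatorname{Var}(X(\pi)-X(\pi'))\le2T\varepsilon.$$
Taking $\pi'$ to be the translate of $\pi$ by $(n,-n)$ gives $\operatorname{Var}X(\pi)\le4n^2$. This proves the variance bound.

Choose a representative $\pi_A$ of each class. For $A\in\mathcal A_j$ with parent $A'$, the increment $\Delta_A=X(\pi_A)-X(\pi_{A'})$ has variance at most $Cn2^j$. Lemma 2.2, applied to $\Delta_A/(2^jm^{1/4})$, gives
$$\Delta_A\le2^jm^{1/4}(\ell(A)+R_j)+Cnm^{-1/4}.$$
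Sum along $A_m(\pi),\dots,A_0(\pi)$ and use Proposition 2.1(ii). This yields $\mathsf E\max_\pi X(\pi)\le Cnm^{3/4}$. □

*Proof of Theorem 2.3: lower bound.* Let $g(x)=\sin^2(\pi x)$ on $[0,1]$, and $g=0$ elsewhere. For a cube $B$ with lower corner $p$ and side $s$, put
$$g_B(v)=g\big((v_1-p_1)/s\big)\,g\big((v_2-p_2)/s\big).$$
Since $g$ is unimodal, $g_B$ is an average of indicators of rectangles in $B$.

We check (P). The middle half of a column contains $s/2$ integers $t$. On this range, an admissible $\gamma_2$ increases by at most $3s/4$, at speed at least $1/2$. So it is within $s/32$ of $s\mathbb Z$ for at most $s/8+1$ of these integers. The remaining ones give at least $s/4$ sites $(t,\lfloor\gamma_2(t)\rfloor)$. These lie in at most two cubes, and the profile is at least $\frac12\sin^2(\pi/64)$ at each of them.

With independent standard Gaussian steps $\xi_B$, Proposition 4.1 therefore gives
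$$\mathsf E\max_\pi\sum_B\xi_B\,\pi(g_B)\ge cnm^{3/4}. \tag{19}$$

It remains to compare this field with $X$. The functions $g_B$ of disjoint cubes are orthogonal for $\mathcal E$. The discrete Laplacian of $g_B$ is $O(s(B)^{-2})$. Summation by parts thus gives $|\mathcal E(g_B,g_{B'})|\le C4^{-l}$ when $B'\subset B$ lies $l$ levels below $B$. There are $4^l$ such cubes $B'$, so Cauchy–Schwarz yields
$$\mathcal E\Big(\sum_Bc_Bg_B\Big)\le C\sum_{l\ge0}2^{-l}\sum_Bc_B^2\le C\sum_Bc_B^2.$$
Use $x=\sum_Bc_Bg_B$ with $c_B=\langle\mu,g_B\rangle$, suitably normalized, in (18). We obtain
$$\sum_B\langle\mu,g_B\rangle^2\le C\operatorname{Var}\langle\mu,X\rangle.$$
Apply this with $\mu=1_\pi-1_{\pi'}$. The Sudakov–Fernique inequality then transfers (19) to the free field. □

## 8. Examples with heavy tails

In both examples, the two truncation levels in Theorem 2.1 have the same order. For right tails that are polynomially heavier than $x^{-d}$, they need not, and we make no claim of sharpness there.

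### 8.1. A heavy left tail

Suppose that $\mathsf P\{\xi<-x\}\asymp x^{-\alpha}$ with $1<\alpha<2$, and that $\mathsf E(\xi^+)^d<\infty$. Then $\mathsf E\psi_r(\xi/h)\asymp h^{-\alpha}$ as $h\to\infty$, uniformly in $r$. Both levels have order $m^{1/(2\alpha)}$, so
$$\mathsf EL_n\asymp n(\log n)^{(\alpha+1)/(2\alpha)}.$$
Thus a heavier *negative* tail increases the last passage time. The path can avoid the large negative steps, and the remaining steps have positive mean.

### 8.2. A critical right tail

Suppose that $\mathsf P\{\xi>x\}\asymp x^{-d}$ and $\mathsf E(\xi^-)^2<\infty$. Let $r\in\{\sqrt n,n\}$, and let $h\le m$ be large. The event $\{\xi>h\}$ contributes order $mh^{-d}$ to $\mathsf E\psi_r(\xi/h)$. Its complement contributes order $h^{-2}$ if $d\ge3$, and $O(h^{-2}\log h)$ if $d=2$.

Both levels therefore have order $\max(m^{1/4},m^{3/(2d)})$, and
$$\mathsf EL_n\asymp n(\log n)^{\max\{3/4,\;(d+3)/(2d)\}}.$$
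The exponent is $5/4$ in the plane. Big jumps determine the order for $d<6$, small steps determine it for $d>6$, and the two contributions are comparable for $d=6$.
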